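# Kac's program for inverse power law forces: uniform-in-time propagation of chaos at an algebraic rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kac's $N$-particle system converges to the spatially homogeneous Boltzmann equation without cutoff at a rate $N^{-\alpha}$, uniformly in time, for hard, moderately soft and very soft potentials. The convergence holds in Wasserstein distance, in $L^1$ for the marginals, and for the entropy. The kernel must satisfy the Fisher information criterion of Imbert, Silvestre and Villani, and the initial density must be a Schwartz function. For Maxwell molecules we also improve the exponent $1/3$ of Cortez and Fontbona to $1/2$, which answers their question.

## 1. Introduction

### Setting

For $v,w\in\mathbb R^3$ and $\sigma\in\mathbb S^2$, write
$$x=v-w,\qquad v'=\tfrac12(v+w+|x|\sigma),\qquad w'=\tfrac12(v+w-|x|\sigma).$$
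Let $A_\theta\Phi(v,w)$ be the average of $\Phi(v',w')$ over the $\sigma$ that make an angle $\theta$ with $x$. The collision kernel is $B=|x|^\gamma b(\cos\theta)$, symmetrized as usual so that $\theta\le\pi/2$. Put $\beta(\theta)=2\pi b(\cos\theta)\sin\theta$ and
$$\mathcal R=\int_0^{\pi/2}(A_\theta-1)\beta(\theta)\,d\theta,\qquad L=|x|^\gamma\mathcal R .$$
The Boltzmann equation is $\partial_tf=Q(f,f)$, where
$$\langle Q(g,f),\varphi\rangle=\int f\,\mathcal K_g\varphi,\qquad \mathcal K_g\varphi(v)=\int L(\varphi\otimes1)(v,w)\,g(dw).$$

Kac's system has generator $\frac1N\sum_{i<j}L_{ij}$, where $L_{ij}$ is $L$ acting on $(v_i,v_j)$. Precisely, its semigroup $S_t$ is the limit of the semigroups with bounded kernels $\min(B,n)$; see Section 6. Let $F_t^N=S_tf_0^{\otimes N}$, with $k$-particle marginal $F^{N,k}_t$. Let $\mu^N_t$ be the empirical measure of a configuration with law $F^N_t$.

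We assume
$$\beta(\theta)\asymp\theta^{-1-\nu},\qquad 0<\nu<2,\qquad|\gamma+\nu|<1,\qquad|\gamma|\le2\sqrt{\Lambda_b}.\tag{A}$$
In particular $-3<\gamma<1$. A repulsive force $r^{-q}$ with $q>2$ has $\nu=2/(q-1)$ and $\gamma=1-2\nu$, so it satisfies the first three conditions.

The last condition is the criterion of Imbert, Silvestre and Villani [ISV, Theorem 1.2] for the decay of the Fisher information. Here $\Lambda_b$ is the best constant in their inequality on the sphere. They prove $\Lambda_b\ge1$, so the condition is automatic for $\gamma\ge-2$, that is, for $q\ge7/3$. It holds for all $\gamma\in(-3,1)$ when $b$ is subordinate to the spherical heat kernel. For the remaining inverse power laws, $2<q<7/3$, it is verified in [ISV] by a numerical comparison of kernels.

### Previous results

Kac [K] asked for a derivation of the Boltzmann equation, and of its relaxation to equilibrium, from the particle system. The second part requires estimates that are uniform in time.

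- **Maxwell molecules and hard spheres.** Mischler and Mouhot [MM] proved uniform-in-time estimates for both models. For Maxwell molecules, Cortez and Fontbona [CF] obtained the uniform rate $N^{-1/3+\varepsilon}$ in $W_2^2$. For hard spheres, algebraic rates are due to Norris [N] and, uniformly in time, to Heydecker [Hey].
- **Hard potentials without cutoff.** Rates are known on bounded time intervals; see Liu, Xu and Zhang [LXZ1].
- **Soft potentials.** Convergence without a rate was proved by Fournier and Mischler [FM] for moderately soft potentials and by Tabary [T] for very soft ones. Liu, Xu and Zhang [LXZ2] obtained a rate in a moderately soft regime.
- **The Landau–Coulomb equation.** For this related model, Feng and Wang [FW] proved an almost optimal entropy estimate on bounded time intervals, and the uniform-in-time rate $\exp(-c(\log N)^{1/5})$.

To my knowledge, no rate was known for the Boltzmann equation with very soft potentials. No uniform-in-time rate was known for any inverse power law with $q>2$ other than Maxwell's.

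### New results

Let $M$ be the standard Gaussian on $\mathbb R^3$, $H(F|G)=\int F\log(F/G)$ and $I(F)=\int|\nabla F|^2/F$. The distance $W_2$ is not normalized by the dimension.

**Theorem 1.** *Assume (A). There is $\alpha>0$, depending only on the kernel, with the following property. Let $f_0$ be a probability density in the Schwartz space $\mathcal S$, normalized by $\int vf_0=0$ and $\int|v|^2f_0=3$. Then there is $C$ such that, for all $t\ge0$, $N\ge2$ and $k\le N$:*

*(a)* $\ \mathbb E\,W_2^2(\mu^N_t,f_t)+\frac1NW_2^2(F^N_t,f_t^{\otimes N})\le CN^{-\alpha}$;

*(b)* $\ \|F^{N,k}_t-f_t^{\otimes k}\|_{L^1}\le C\sqrt k\,N^{-\alpha}$;

*(c)* $\ \big|\frac1NH(F^N_t|M^{\otimes N})-H(f_t|M)\big|\le CN^{-\alpha}$.

*Moreover, $\frac1NH(F^N_t|M^{\otimes N})\le C_n(1+t)^{-n}+CN^{-\alpha}$ for every $n$.*

No lower bound, exponential moment or closeness to equilibrium is assumed. On the other hand, $\alpha$ is small and not optimized, and the qualitative results above allow rougher data.

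Cortez and Fontbona asked whether their exponent $1/3$ is intrinsic to binary collisions, since Nanbu's one-sided collisions give $1/2$. A short separate argument shows that it is not.

**Theorem 2.** *Under the hypotheses of [CF, Theorem 1] ($\gamma=0$, $0<\nu<1$, $f_0$ has a moment of order greater than $4$, and the initial law $G_0^N$ is symmetric with finite second moment),*
$$\mathbb E\,W_2^2(\mu^N_t,f_t)\le \tfrac CNW_2^2(G_0^N,f_0^{\otimes N})+C(1+t)^2N^{-1/2}.$$
*Under the hypotheses of [CF, Theorem 2], with bounded moments of order $p\ge4$, the last term can be replaced by $C_\varepsilon N^{-(p-2)/(2p)+\varepsilon}$.*

### Method

Theorem 1 has three main ingredients.

1. A maximal inequality in time for the Fisher information of the mollified empirical measure (Lemma 7).
2. A commutator estimate showing that the mollified empirical measure solves the Boltzmann equation up to an algebraically small error in $L^1$ (Lemma 9).
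3. A weak–strong stability estimate in weighted $L^1$ whose constants grow only polynomially in time (Proposition 5).

These give the result up to a time $N^{\alpha_0}$. After that time, the monotonicity of the $N$-particle entropy takes over.

Several ideas are borrowed. The decay of the $N$-particle Fisher information is used in [CG, FM, T], and mollified empirical measures in [FH]. The linearized flow is central in [MM, N], and $L^1$ stability without cutoff goes back to [DM]. The operator splittings are in the spirit of [GMM], and the commutator estimate in that of [DL]. The proof of Lemma 3 follows the strategy of [TV, CCL]. The passage from $W_2$ to entropy is as in [HM].

## 2. Notation and quoted results

Put $s=\nu/2$, $a=\frac12\min(1,\gamma+3)$, $\langle v\rangle=(1+|v|^2)^{1/2}$, $\omega_0=1$, and $\omega_k=1+|v|^k$ for $k>0$. We use the norms
$$\|u\|_k=\int|u|\omega_k,\qquad[u]_n=\sup_v\,\langle v\rangle^n\sum_{j\le2}|\nabla^ju|,\qquad\|u\|_{H^j_l}=\|\langle v\rangle^lu\|_{H^j}.$$
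We write $\varphi\oplus\varphi$ for $\varphi(v)+\varphi(w)$. In any dimension, $G_\eta$ is the centered Gaussian with covariance $\eta^2\mathrm{Id}$, and $P_\eta$ is convolution with $G_\eta$.

A set of nonnegative functions is *admissible* if it is bounded in $\mathcal S$ and all its members have mass at least $1/2$. The Fisher information is bounded on admissible sets [ISV, §2.2].

We use the following known results.

**(T1) Existence** ([He1]; [ISV, Theorems 1.2, 1.6, 2.1]). Every nonnegative $f_0\in\mathcal S$ gives a nonnegative solution $f\in C^1([0,\infty);\mathcal S)$. It conserves mass, momentum and energy, and $I(f_t)\le I(f_0)$. Its entropy decreases at the rate
$$D(f)=\tfrac14\iiint B\,(\Phi'-\Phi)\log(\Phi'/\Phi),\qquad\Phi=f\otimes f,\quad\Phi'=\Phi(v',w').$$

**(T2) Two-particle Fisher information** ([ISV, §§3, 5]; this is the lifted inequality that proves their Theorem 1.2). Let $\Phi(v,w)=\Phi(w,v)$ be smooth and positive, and equal to a multiple of $M\otimes M$ outside a compact subset of $\{v\ne w\}$. Then $I(e^{tL}\Phi)$ is nonincreasing.

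**(T3) Sobolev bounds** ([He2, Theorems 1.1, 1.2]). There are $l_0,A_0$, depending only on the kernel, such that
$$|\langle Q(g,u),\varphi\rangle|\le C\|g\|_{H^0_{l_0}}\|u\|_{H^s_{l_0}}\|\varphi\|_{H^s_{\gamma/2}},$$
$$\langle Q(g,u),u\rangle\le-c\|u\|^2_{H^s_{\gamma/2}}+C(1+\|g\|_{H^0_{l_0}})^{A_0}\|u\|^2_{H^0_{\gamma/2}}\qquad(g\ge0).$$
In the second bound, $c$ and $C$ depend on a lower bound for the mass of $g$ and on upper bounds for $\|g\|_2$ and $\int g\log(1+g)$.

**(T4) Entropy production** ([V, Theorem 2.1]). For a probability density $f$ with mean $0$ and energy $3$,
$$\Big(3-\max_{|e|=1}\int(v\cdot e)^2f\Big)H(f|M)\le C\iiint(1+|x|^2)(\Phi'-\Phi)\log(\Phi'/\Phi)\,d\sigma\,dv\,dw.$$
The first factor is at least $2/I(f)$, by the Cramér–Rao inequality.

**(T5) Empirical measures** ([FG, Theorem 1]). If $f$ has a moment of order greater than $4$, the empirical measure $\mu$ of $N$ independent samples satisfies $\mathbb EW_2^2(\mu,f)\le CN^{-1/2}$. The proof uses independence only through the bound $\mathbb E|\mu(E)-f(E)|\le\min\big(2f(E),C\sqrt{f(E)/N}\big)$ for Borel sets $E$.

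We also use Pinsker's inequality, Talagrand's inequality $W_2^2(F,M^{\otimes N})\le2H(F|M^{\otimes N})$, and the HWI inequality [OV] in the form
$$\Big|\int F\log F-\int G\log G\Big|\le W_2(F,G)\max(I(F),I(G))^{1/2}.$$
Finally, the Hardy and Sobolev inequalities in $\mathbb R^3$ give
$$\sup_v\int\frac{f(w)\,dw}{|v-w|^2}\le I(f),\qquad\|f\|_{L^3}+\|\nabla f\|_{L^{3/2}}\le CI(f).\tag{1}$$

## 3. The collision operator

We have $w'-w=-(v'-v)$ and $|v'-v|=|x|\sin\frac\theta2$. At fixed $\theta$, the average of $v'-v$ is $-x\sin^2\frac\theta2$. Taylor's formula therefore gives, also for Banach-valued $\varphi$,
$$\begin{aligned}|\varphi(v')+\varphi(w')-\varphi(v)-\varphi(w)|&\le C\theta|x|^2\sup|\nabla^2\varphi|,\\ |(A_\theta-1)(\varphi\oplus\varphi)|&\le C\theta^2|x|^2\sup|\nabla^2\varphi|,\end{aligned}\tag{2}$$
where the suprema are over the ball with diameter $[v,w]$. Similarly, for even $p\ge4$,
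$$|(A_\theta-1)(\omega_p\otimes1)|\le C\theta^2|x|(|v|+|w|)^{p-1}.\tag{3}$$

**Lemma 1 (Povzner inequality).** *For even $p\ge4$ there is $K\ge2$ such that*
$$(A_\theta-1)(\omega_p\oplus\omega_p)\le-\tfrac14\sin^2\theta\,|v|^p\qquad\text{for }|w|\le|v|/K,\quad\theta\in[0,\pi].$$

*Proof.* With an azimuthal angle $\phi$,
$$|v'|^2=\cos^2\tfrac\theta2\,|v|^2+\sin^2\tfrac\theta2\,|w|^2+\sin\theta\,|v\times w|\cos\phi,$$
and $|w'|^2=|v|^2+|w|^2-|v'|^2$. Raise both to the power $p/2$, add, and average in $\phi$. The terms $|v|^p$ and $|w|^p$ have coefficient $\cos^p\frac\theta2+\sin^p\frac\theta2\le1-\frac12\sin^2\theta$. Every other term is at most $C\sin^2\theta\,|v|^{p-2}|w|^2$. ∎

Hence $\Theta_p=L(\omega_p\oplus\omega_p)$ satisfies
$$\Theta_p\le-c|v|^{p+\gamma}\ \text{ if }|w|\le|v|/K,\qquad|\Theta_p|\le C|x|^{\gamma+2}(|v|+|w|)^{p-2}\ \text{ always}.\tag{4}$$

**Lemma 2.** *The map $Q:\mathcal S\times\mathcal S\to\mathcal S$ is continuous, and*
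$$\|Q(g,u)\|_k\le C\|g\|_{2k+7}[u]_{k+7}.\tag{5}$$
*For $g,u\in\mathcal S$ with $g\ge0$, and for $p=0$ or $p\ge4$ even,*
$$\int Q(g,u)\operatorname{sgn}(u)\,\omega_p\le\int|u|\,\mathcal K_g\omega_p.\tag{6}$$
*Uniformly for $f$ in an admissible set, the functions $Q_w=Q(\delta_w,f)$ satisfy*
$$\|Q_w\|_0\le C\langle w\rangle,\qquad\|Q_w-Q_{\bar w}\|_4\le C|w-\bar w|^a(\langle w\rangle+\langle\bar w\rangle)^{15},\tag{7}$$
$$\mathcal K_f\omega_p(w)+\|Q_w\|_p\le C-c\langle w\rangle^{p+\gamma}\qquad(p\ge4\text{ even}).\tag{8}$$

*Proof.* The vector $v'-w$ has length $|x|\cos\frac\theta2$ and makes an angle $\theta/2$ with $x$. Spherical averages are self-adjoint, so a dilation about $w$ gives, for any $f\in\mathcal S$,
$$Q_w(v)=|x|^\gamma\int_0^{\pi/2}\Big[(\cos\tfrac\theta2)^{-3-\gamma}\operatorname{avg}_ef(v+e\tan\tfrac\theta2)-f(v)\Big]\beta(\theta)\,d\theta.\tag{9}$$
The average is over the circle $e\perp x$, $|e|=|x|$.

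Locally we can write $e=e_1(x)\cos\phi+e_2(x)\sin\phi$ with $|\nabla e_i|\le C$. Both $e$ and $\nabla_xe$ have mean zero in $\phi$. Since $e\perp x$, we also have $\langle v+re\rangle\ge c\langle x\rangle/\langle w\rangle$ for all real $r$. Taylor's formula now yields
$$|Q_w(v)|+|x||\nabla_wQ_w(v)|\le C_n[f]_n\,|x|^\gamma\langle x\rangle^{2-n}\langle w\rangle^n.$$
Taking $n=k+7$ proves (5). Continuity on $\mathcal S$ follows from the same bound and the rule $\partial Q(g,u)=Q(\partial g,u)+Q(g,\partial u)$.

For the Hölder bound in (7), we may assume $d=|w-\bar w|\le1$. Take $n=11$. Use the bound on $Q_w$ and $Q_{\bar w}$ where $|x|\le2d$, and the bound on the gradient elsewhere.

With an angular cutoff, (6) follows from the positivity of the gain operator. The cutoff is removed by dominated convergence, using (3) and the Taylor bound on the bracket in (9).

Now let $f$ be admissible. Since $f\ge0$ and $3+\gamma>0$, the bracket in (9) is at least $-C_n\min(1,\theta^2|x|^2)\langle v\rangle^{-n}$. So the negative part satisfies $(Q_w)_-\le C_n|x|^{\gamma+\nu}\langle v\rangle^{-n}$, and $\|(Q_w)_-\|_p\le C\langle w\rangle$. As $\int Q_w=0$, this gives the first bound in (7). Finally,
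$$\mathcal K_f\omega_p(w)+\|Q_w\|_p=\int\Theta_p(w,v)f(v)\,dv+2\|(Q_w)_-\|_p .$$
So (8) follows from (4), the rapid decay of $f$, and $p+\gamma>1$. ∎

## 4. The Boltzmann flow and its linearization

We use the standard interpolation inequalities between the spaces $H^j_l$, together with $\|u\|_{H^{-2}_l}\le C\|u\|_l$. The norms $\|\cdot\|_{H^m}+\|\cdot\|_p$ generate the topology of $\mathcal S$.

**Lemma 3.** *Every Schwartz seminorm of $f_t$ grows at most polynomially in $t$, uniformly for $f_0$ in an admissible set. For $f_0$ as in Theorem 1, $H(f_t|M)$ and every seminorm of $f_t-M$ are $O(t^{-n})$ for all $n$. In particular, $\{f_t:t\ge0\}$ is admissible.*

*Proof. Step 1: moments.* For even $p\ge4$,
$$\frac d{dt}\|f\|_p=\iint_{|w|\le|v|}\Theta_p\,f(v)f(w)\,dv\,dw.$$
Fix a large $v$ and let $E=\{w:|v|/K\le|w|\le|v|\}$. The energy bound gives $\int_Ef\le C|v|^{-2}$. By (1) and Cauchy–Schwarz, $\int_E|x|^{-1}f\le C|v|^{-1}$. On $E$ we have $|x|^{\gamma+2}\le|x|^{-1}+C|v|^{(\gamma+2)_+}$. So (4) gives
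$$\int_{|w|\le|v|}\Theta_pf(w)\,dw\le-c|v|^{p+\gamma}+C|v|^{p-3}+C|v|^{p+\gamma-2}\le0 .$$
For bounded $v$ this integral is bounded, by (1) and (4). Hence $\|f_t\|_p\le C_p(1+t)$ for every $p$.

*Step 2: derivatives.* By (1), $f_t$ is bounded in $W^{1,3/2}\subset H^{1/2}$. Interpolating with Step 1 gives $\|f_t\|_{H^{1/4}_l}\le C_l(1+t)$ for every $l$. Fix an integer $m\ge1$ and put $Y=\|f\|_{H^{m+s}_{\gamma/2}}$. For real $j\in[0,m+s)$ and any $l$, interpolation gives
$$\|f\|_{H^j_l}\le C(1+t)\,Y^{(j-1/4)_+/(m+s-1/4)}.$$
By Leibniz's rule and (T3),
$$\frac d{dt}\|f\|^2_{H^m}\le-cY^2+C(1+t)^{A_0}\|f\|^2_{H^m_{\gamma/2}}+CY\sum_{j=1}^m\|f\|_{H^j_{l_0}}\|f\|_{H^{m-j+s}_{l_0}}.$$
Each positive term carries a power of $Y$ strictly less than $2$. By Young's inequality, the right side is bounded by a polynomial in $t$. This proves the first assertion.

*Step 3: entropy.* Fix $n$ and take $t$ large. Put
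$$\tilde f=(1-t^{-n})f+t^{-n}M,\qquad\tilde\Phi=\tilde f\otimes\tilde f,\qquad\mathcal E=1+|v|^2+|w|^2.$$
By Step 2, $|\log(\tilde f/M)|\le C\langle v\rangle^2\log t$. Since $f\le\tilde f/(1-t^{-n})$, it follows that
$$H:=H(f|M)\le H(\tilde f|M)+Ct^{-n}\log t.$$
Apply (T4) to $\tilde f$, whose Fisher information is bounded. Use the inequality $(y-z)\log\frac yz\le C(1+|\log\frac yz|)(\sqrt y-\sqrt z)^2$ and the bound $\iint\mathcal E^2|\tilde\Phi-\Phi|\le Ct^{1-n}$. This gives
$$H\le C\log t\,\Big(t^{1-n}+\iiint\mathcal E^2\big(\sqrt{\Phi'}-\sqrt\Phi\big)^2\Big).$$
Put $r=t^{1/10}$ and split the integral into three parts.

- The region $\mathcal E>r^2$ contributes $O(t^{-n})$, by Step 1.
- In the region $\mathcal E\le r^2$, $|x|\ge r^{-3}$, we have $B\ge cr^{-3}$ on a hemisphere, and $\Phi'$ is even in $\sigma$. It contributes at most $Cr^7D(f)$.
- The rest contributes at most $Cr^4\iint_{|x|<r^{-3}}(\sqrt\Phi-\sqrt{M\otimes M})^2$. By (1), balls of radius $r^{-3}$ have $f$-mass and $M$-mass $O(r^{-6})$. So this part is at most $Cr^{-2}\int(\sqrt f-\sqrt M)^2\le Cr^{-2}H$.

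For large $t$ we obtain $H\le t^{4/5}D(f)+t^{2-n}$. Thus $H'\le-t^{-4/5}(H-t^{2-n})$, and $H=O(t^{2-n})$. Pinsker's inequality and interpolation with Steps 1 and 2 finish the proof. ∎

From now on $f_t$ is the solution in Theorem 1. Write $\mathcal L_gu=Q(g,u)+Q(u,g)$.

**Lemma 4.** *The equation $\partial_tu=\mathcal L_{f_t}u$ has a unique evolution family $U(t,r)$, $0\le r\le t$, on $\mathcal S$. For every Schwartz seminorm $|\cdot|$ there is a seminorm $|\cdot|'$, independent of $f_0$, such that*
$$|U(t,r)u|\le C(1+t)^4|u|'.$$

*Proof.* The seminorm $|\cdot|'$ may change from line to line.

*Step 1: a priori bounds.* Let $\partial_tu=\mathcal L_{g_t}u-\chi u$ in $\mathcal S$, where $\{g_t\}$ is admissible and $0\le\chi\in C_c^\infty$. By (6) and (8),
$$\frac d{dt}\|u\|_p\le\int\big(C-c\langle v\rangle^{p+\gamma}-\chi\big)|u|.\tag{10}$$
With $Y=\|u\|_{H^{m+s}_{\gamma/2}}$, (T3) gives $\frac d{dt}\|u\|^2_{H^m}\le-cY^2+CY\|u\|_{H^m_l}$ for some $l$. By interpolation and Young's inequality, there is $p(m)$ with
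$$\frac d{dt}\|u\|^2_{H^m}\le C\|u\|^2_{p(m)}.$$
So each norm $\|u\|_{H^m}+\|u\|_p$, with $p\ge p(m)$ even, grows at most exponentially. Moreover, for every seminorm,
$$|u_t|\le C(1+t)^{3/2}\Big(|u_r|'+\sup_{[r,t]}\|u\|_0\Big).\tag{11}$$

*Step 2: existence.* Let $u_r\in C_c^\infty$ satisfy $f_r+\lambda u_r\ge0$ for small $\lambda>0$. Let $f^\lambda$ solve the Boltzmann equation with this datum at time $r$. Then $u^\lambda=(f^\lambda-f)/\lambda$ solves $\partial_tu^\lambda=\mathcal L_{(f+f^\lambda)/2}u^\lambda$.

By Lemma 3 and Step 1, $u^\lambda$ and $\partial_tu^\lambda$ are bounded in $\mathcal S$ on bounded time intervals. A subsequence therefore converges, as $\lambda\to0$, to a solution of the linearized equation. Linearity and density give a solution for every datum in $\mathcal S$, and (10) gives uniqueness.

The same construction applies with $f\equiv M$. The flow of $\mathcal L_M-\chi$ is then given by the Dyson series, which converges in each norm of Step 1.

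*Step 3: the flow at equilibrium.* Take $f\equiv M$ and $u_0\in C_c^\infty$. The H-theorem gives
$$\int\Big(f^\lambda_t\log\frac{f^\lambda_t}M-f^\lambda_t+M\Big)\le\lambda^2\int\frac{u_0^2}M.$$
The left side is at least $c\|f_t^\lambda-M\|_0^2$. Letting $\lambda\to0$,
$$\|e^{t\mathcal L_M}u_0\|_0\le C\|u_0\|_{L^2(1/M)}.\tag{12}$$

Now let $u_0\in\mathcal S$. Choose $\chi$ so that the right side of (10) is nonpositive for $p=4$ and $g=M$. Put $\bar u_t=e^{t(\mathcal L_M-\chi)}u_0$. Then $\|\bar u_t\|_4\le\|u_0\|_4$, so (11) gives $\|\bar u_t\|_{L^2}\le C(1+t)^{3/2}|u_0|'$. Apply (12) inside the formula
$$e^{t\mathcal L_M}u_0=\bar u_t+\int_0^te^{(t-r)\mathcal L_M}(\chi\bar u_r)\,dr.$$
We obtain $\|e^{t\mathcal L_M}u_0\|_0\le C(1+t)^{5/2}|u_0|'$.

*Step 4: the flow along $f_t$.* Let $u_t=U(t,r)u_r$ and $y(t)=\sup_{[r,t]}\|u\|_0$. Write $\mathcal L_{f_t}=\mathcal L_M+\mathcal L_{f_t-M}$. Duhamel's formula, Step 3, Lemma 3 and (11) give
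$$y(t)\le C(1+t)^{5/2}\Big(|u_r|'+\int_r^t(1+t')^{-5}y(t')\,dt'\Big).$$
By Gronwall's lemma, $y(t)\le C(1+t)^{5/2}|u_r|'$. Now use (11) again. ∎

## 5. Weak–strong stability with polynomial loss

**Proposition 5.** *There are $A$, depending only on the kernel, and $R_0$ such that the following holds for $R\ge R_0$ and $T\le R$. Let $g,\xi:[0,T]\to\mathcal S$ be bounded and measurable, with each $g_t$ a probability density, and suppose that*
$$g_t=f_0+\int_0^t\big(Q(g_r,g_r)+e_r\big)\,dr+\xi_t .$$
*Assume*
$$\sup_t\|g_t\|_{30}\le R,\qquad\int_0^TI(g_t)\,dt\le R,\qquad\int_0^T\|e_t\|_4\,dt\le R^{-A},\qquad\sup_t\,[\xi_t]_{19}\le R^{-A}.$$
*Then $\sup_{t\le T}\|g_t-f_t\|_4\le R^{-1}$.*

*Proof.* Put $h=g-f-\xi$. Then $h_0=0$ and
$$\partial_th=Q(g,h)+Q(h,f)+\tilde e,\qquad\tilde e=e+Q(g,\xi)+Q(\xi,f).$$
By (5), $\int_0^T\|\tilde e\|_4\,dt\le CR^{2-A}$.

*Splitting.* Let $\eta=R^{-31/a}$ and $\mathcal Tz=P_\eta(z\mathbf 1_{|v|\le R^2})$. Each Schwartz seminorm of $\mathcal Tz$ is at most a fixed power of $R$ times $\|z\|_0$. Define $u$ by the linear Volterra equation
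$$u_t=\int_0^tU(t,r)\,Q\big(\mathcal T(h_r-u_r),f_r\big)\,dr,$$
which is solved by iteration in $C([0,T];L^1)$. Put $z=h-u$. By Lemma 4, $u$ takes values in $\mathcal S$, and for large $R$,
$$[u_t]_{11}\le R^{A_1}\sup_{r\le t}\|z_r\|_0,\tag{13}$$
where $A_1>0$ depends only on the kernel. The remainder satisfies $z_0=0$ and
$$\partial_tz=Q(g,z)+Q(z-\mathcal Tz,f)+Q(g-f,u)+\tilde e.\tag{14}$$

*Bootstrap.* Set $A_2=2A_1+3$ and $A=A_1+A_2+7$. Work on the maximal interval $[0,t^*]\subset[0,T]$ on which $\|h\|_4\le R^{-A_2}$. There, Cauchy–Schwarz gives
$$\|g-f\|_{15}\le C\big(\|g-f\|_0\,\|g-f\|_{30}\big)^{1/2}\le CR^{-A_1-1}.\tag{15}$$

We estimate $\|z\|_\omega=\int|z|\omega$, where $\omega=1+R^{-4}\omega_4$. This weight satisfies
$$R^{-4}\langle v\rangle^3\le CR^{-1}\omega\ \text{ everywhere},\qquad\langle v\rangle\le CR^{-1}\omega\ \text{ for }|v|>R^2.$$

For the second term of (14), write
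$$Q(z-\mathcal Tz,f)=\int_{|w|>R^2}z(w)Q_w\,dw+\int_{|w|\le R^2}z(w)\int G_\eta(w-\bar w)(Q_w-Q_{\bar w})\,d\bar w\,dw.$$
By (7) and $\eta^aR^{30}=R^{-1}$,
$$\|Q(z-\mathcal Tz,f)\|_\omega\le CR^{-1}\|z\|_\omega+R^{-4}\int|z(w)|\,\|Q_w\|_4\,dw.$$

By (6), the first term of (14) contributes at most $R^{-4}\int|z|(\mathcal K_f\omega_4+\mathcal K_{g-f}\omega_4)$. Use (3), treating $|x|\ge1$ directly and $|x|<1$ by (1). This gives
$$|\mathcal K_{g-f}\omega_4(v)|\le C\|g-f\|_5\langle v\rangle^{4+\gamma}+C(1+I(g))\langle v\rangle^3.$$
By (15), for large $R$ the first term here is absorbed by the negative term in (8).

The third term of (14) is controlled by (5), (13) and (15). Altogether,
$$\frac d{dt}\|z\|_\omega\le CR^{-1}(1+I(g_t))\sup_{r\le t}\|z_r\|_\omega+2\|\tilde e\|_4.$$
The coefficient has a bounded integral over $[0,T]$, so $\sup_{[0,t^*]}\|z\|_\omega\le CR^{2-A}$. With (13), we get $\|h\|_4\le CR^{A_1+6-A}=CR^{-A_2-1}$ on $[0,t^*]$. For large $R$, continuity of $h$ forces $t^*=T$, and the claim follows. ∎

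## 6. A priori bounds for the particle system

### An approximation with bounded rates

On each sphere where $v+w$ and $|x|$ are fixed, $e^{\tau L}$ is a rotation invariant Markov operator. Hence
$$L^\tau:=\frac{e^{\tau L}-1}\tau=\int_{[0,\pi]}(A_\theta-1)\,\beta^\tau_{|x|}(d\theta),\qquad\int\theta^2\beta^\tau_{|x|}(d\theta)\le C|x|^\gamma,\tag{16}$$
where $\beta^\tau_{|x|}$ has mass $1/\tau$. The inequality follows by evaluating on a spherical harmonic of degree one.

Let $\mathbf V_t$ be the jump process with generator $\frac1N\sum_{i<j}L^\tau_{ij}$ and initial law $f_0^{\otimes N}$. Let $S^\tau_t$ be its semigroup, which is self-adjoint on $L^2(\mathbb R^{3N})$.

Expanding in spherical harmonics shows that, as $\tau\downarrow0$, the Dirichlet forms increase to
$$\frac1{2N}\sum_{i<j}\iint B(v_i-v_j,\sigma)\,(F(\mathbf v'_{ij})-F(\mathbf v))^2\,d\sigma\,d\mathbf v,$$
taken with its maximal domain. Here $\mathbf v'_{ij}$ is the configuration after the collision. This form is finite on $C_c^\infty$. The forms with kernels $\min(B,n)$ increase to the same limit.

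By monotone convergence of forms [S], both families of semigroups converge strongly in $L^2$ to the same semigroup $S_t$. The law of the total energy is conserved. Hence $S_t$ is Markov, it preserves $M^{\otimes N}$, and
$$S^\tau_tf_0^{\otimes N}\to F^N_t\quad\text{in }L^1\big((1+|\mathbf v|^2)\,d\mathbf v\big).\tag{17}$$
Unless indicated, the constants below do not depend on $\tau$ or $N$.

**Lemma 6.** *If $F\ge0$ is integrable and symmetric, then $I(S^\tau_tF)\le I(F)$. Consequently $I(F^N_t)\le NI(f_0)$.*

*Proof.* First, $I(e^{\tau L}\Phi)\le I(\Phi)$ for every symmetric $\Phi\ge0$ with $\sqrt\Phi\in H^1(\mathbb R^6)$. Indeed, the diagonal has codimension $3$, so $\sqrt\Phi$ is an $H^1$ limit of symmetric $\psi_n\in C_c^\infty(\{v\ne w\})$. Apply (T2) to $\psi_n^2+\frac1nM\otimes M$, and use the subadditivity and lower semicontinuity of $I$.

Apply this in the variables $(v_i,v_j)$, and Jensen's inequality to the derivatives in the other variables. We get $I(e^{\tau L_{ij}}F)\le I(F)$. The average of the operators $e^{\tau L_{ij}}$ over all pairs preserves symmetry and, by convexity, does not increase $I$. Finally, $S^\tau_t$ is a Poisson mixture of powers of this average. The last assertion follows from (17) and lower semicontinuity. ∎

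### A maximal inequality for the Fisher information

Set $\delta=N^{-1/8}$. For $\mathbf v\in\mathbb R^{3N}$, define
$$\rho=\frac1N\sum_iG_\delta(\cdot-v_i),\qquad Z=I(\rho),\qquad J=\frac1{N^2}\sum_{i\ne j}|v_i-v_j|^{-2},\qquad m_p=\frac1N\sum_i\omega_p(v_i).$$
Lemma 6 will control the expectation of $Z$ at each time. For very soft potentials we need a higher power of $Z$, and the next lemma provides it.

**Lemma 7.** *For any times $0\le t_1\le\dots\le t_N$, any $T>0$ and any $\lambda\ge1$,*
$$\mathbb P\Big(\max_jZ(\mathbf V_{t_j})\ge2\lambda\Big)\le\frac C\lambda,\qquad\mathbb P\Big(\int_0^TZ(\mathbf V_t)^2dt>13\,T\lambda^2\Big)\le\frac C\lambda.$$

*Proof. Step 1: a static inequality.* We claim that for every integrable $F\ge0$ on $\mathbb R^{3N}$,
$$\int ZF\le\frac{I(F)}N+C\int m_2F.\tag{18}$$
Write $G^i(z)=G_\delta(z-v_i)$ and $\mathsf h(\mathbf v)=\int\rho\log\rho$. Then $\nabla_{v_i}\mathsf h=\frac1N\int G^i\nabla\log\rho$, so $|\nabla\mathsf h|^2\le Z/N$. Also
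$$\Delta\mathsf h=-Z+\int\frac1{N^2\rho}\sum_i\frac{|z-v_i|^2}{\delta^4}(G^i)^2\,dz.$$
The integrand is at most $C\delta^{-5}/N$, so the region $|z|\le1/\delta$ contributes at most $C$. In the region $|z|>1/\delta$, use $G^i\le N\rho$ and $1\le\delta^2|z|^2$. That region contributes at most $Cm_2$. Integrating by parts,
$$\int ZF\le\int\nabla\mathsf h\cdot\nabla F+C\int m_2F\le\Big(\frac{I(F)}N\int ZF\Big)^{1/2}+C\int m_2F,$$
which proves (18).

*Step 2: $Z$ is Lipschitz.* Jensen's inequality gives $Z\le3\delta^{-2}$ and $\int\rho|\nabla\log\rho|^4\le C\delta^{-4}$. We have
$$\nabla_{v_i}Z=-\frac1N\int\big(2\nabla^2G^i\,\nabla\log\rho-\nabla G^i\,|\nabla\log\rho|^2\big).$$
By Cauchy–Schwarz,
$$|\nabla Z|^2\le\frac CN\int\rho\big(\delta^{-4}|\nabla\log\rho|^2+\delta^{-2}|\nabla\log\rho|^4\big)\le\frac C{N\delta^6}\le C.$$

*Step 3: killing.* Let $\vartheta=\frac\pi2\min(1,(Z/\lambda-1)_+)$. At each time $t_j$, kill the whole system with probability $\sin^2\vartheta(\mathbf V_{t_j})$. Starting from $t_0=0$ and $F_0=f_0^{\otimes N}$, the surviving and killed densities are
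$$F_j=\cos^2\vartheta\ S^\tau_{t_j-t_{j-1}}F_{j-1},\qquad F_j^\dagger=\sin^2\vartheta\ S^\tau_{t_j-t_{j-1}}F_{j-1}.$$
They are all symmetric. Expanding $I(F)=4\int|\nabla\sqrt F|^2$ gives the IMS localization identity
$$I(F\cos^2\vartheta)+I(F\sin^2\vartheta)=I(F)+4\int|\nabla\vartheta|^2F.$$
By Lemma 6 and Step 2, $I(F_j)+I(F_j^\dagger)\le I(F_{j-1})+C$. Summing over $j$ gives $\sum_jI(F_j^\dagger)\le CN$. Energy conservation gives $\sum_j\int m_2F_j^\dagger\le4$.

Each $F^\dagger_j$ is supported in $\{Z\ge\lambda\}$. So (18) bounds the total killing probability $\sum_j\int F^\dagger_j$ by $C/\lambda$. A trajectory with $\max_jZ(\mathbf V_{t_j})\ge2\lambda$ is certainly killed. This proves the first bound.

*Step 4: random times.* Choose the $N$ times uniformly in $[0,T]$, independently of each other and of $\mathbf V$. If the set $\{t\le T:Z(\mathbf V_t)\ge2\lambda\}$ has measure at least $T/N$, one of the times hits it with probability at least $1/2$. So this event has probability at most $C/\lambda$. Outside it,
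$$\int_0^TZ^2\,dt\le4T\lambda^2+9\delta^{-4}T/N\le13\,T\lambda^2.\qquad∎$$

**Lemma 8.** *Let $p\ge4$ be even and $T\ge1$. With probability at least $1-C_p/T$,*
$$\sup_{t\le T}m_p(\mathbf V_t)\le T^{2p},\qquad\int_0^T(J+Z^2)(\mathbf V_t)\,dt\le14\,T^3.\tag{19}$$

*Proof.* Hardy's inequality and Lemma 6 give $\mathbb EJ(\mathbf V_t)\le I(f_0)$. The second bound follows from Markov's inequality and Lemma 7 with $\lambda=T$.

By Lemma 1, $L^\tau(\omega_p\oplus\omega_p)\le0$ unless $1/K\le|w|/|v|\le K$. In that range, (2), (16) and $|x|^{\gamma+2}\le|x|^{-1}+|x|^3$ bound it by
$$C|x|^{-1}(|v||w|)^{(p-2)/2}+C|v|^{p-1}|w|^2.$$
By Cauchy–Schwarz, the generator applied to $m_p$ is therefore at most
$$C(\sqrt J\,m_{p-2}+m_2m_{p-1})\le C(J+m_2)\,m_p^{1-1/p}.$$
By concavity, the generator applied to $m_p^{1/p}$ is at most $C(J+m_2)$. So $m_p^{1/p}(\mathbf V_t)$ is dominated by a nonnegative submartingale whose mean at time $T$ is at most $CT$. Doob's inequality at level $T^2$ gives the first bound. ∎

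## 7. Consistency in $L^1$

Set $\epsilon=N^{-1/32}$, so that $\delta=\epsilon^4$. For a configuration of distinct velocities, put
$$g=P_\epsilon\rho,\qquad\Gamma(v,w)=P_\epsilon G_\delta(\cdot-v)+P_\epsilon G_\delta(\cdot-w),\qquad\mathcal D=\frac1{N^2}\sum_{i<j}L\Gamma(v_i,v_j).$$
Thus $\mathcal D$ is Kac's generator applied to $\mathbf v\mapsto g$.

**Lemma 9.** *There are $a'\in(0,1)$ and an even $p\ge44$, depending only on the kernel, such that*
$$\|\mathcal D-Q(g,g)\|_4\le C\epsilon^{a'}(J+Z^2+m_p^2).$$

*Proof.* Let $\Omega_1,\Omega_2,\Omega_3$ be the vector fields that generate the rotations of $x$ with $v+w$ fixed. Then $\Delta_S=\sum_j\Omega_j^2$ is the spherical Laplacian. Convolution $P_\eta$ on $\mathbb R^6$ commutes with these rotations. Hence it commutes with $\Omega_j$, and with $A_\theta$ and $\mathcal R$, which are functions of $\Delta_S$. Multiplication by $|x|^\gamma$ also commutes with $\Omega_j$, $A_\theta$ and $\mathcal R$.

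For $j=0,1,2$ we have
$$\int G_{2\eta}(x-y)\,|x|^j\,\big||x|^\gamma-|y|^\gamma\big|\,dx\le\begin{cases}C\eta|y|^{\gamma+j-1},&|y|\ge\eta,\\ C\eta^j(\eta^\gamma+|y|^\gamma),&|y|\le\eta.\end{cases}\tag{20}$$
To see this, scale to $\eta=1$. For $|y|\ge1$, use the mean value theorem where $|x-y|\le|y|/2$. Everywhere else, use Gaussian decay and the local integrability of $|x|^\gamma$. On $\mathbb R^6$, the relative velocity marginals of $G_\eta$ and $\eta|\nabla G_\eta|$ are bounded by $CG_{2\eta}$, so (20) applies to both.

*Step 1: from $\mathcal D$ to $P_\epsilon Q(\rho,\rho)$.* Let $|\psi|\le1$, $\varphi=P_\epsilon\psi$ and $\Psi=\frac12\mathcal R(\varphi\oplus\varphi)$. By (2), both $\Psi$ and $P_\delta\Psi=\frac12\mathcal R(P_\delta\varphi\oplus P_\delta\varphi)$ are bounded by $C\epsilon^{-2}|x|^2$. We have
$$\langle\mathcal D,\psi\rangle=\frac1{N^2}\sum_{i\ne j}(|x|^\gamma P_\delta\Psi)(v_i,v_j),\qquad\langle P_\epsilon Q(\rho,\rho),\psi\rangle=\frac1{N^2}\sum_{i,j}P_\delta(|x|^\gamma\Psi)(v_i,v_j).$$
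Compare the summands, with $y=v_i-v_j$.

- If $|y|\ge\delta$, they differ by at most $C\epsilon^{-2}\delta|y|^{\gamma+1}\le C\epsilon^{-2}\delta(|y|^{-2}+|y|^2)$, by (20) with $j=2$.
- If $0<|y|<\delta$, each is at most $C\epsilon^{-2}(|y|^{\gamma+2}+\delta^{\gamma+2})\le C\epsilon^{-2}\delta|y|^{-2}$ in absolute value.
- The diagonal terms contribute at most $C\epsilon^{-2}\delta^{\gamma+2}/N\le C\epsilon^{-2}\delta$ in total.

Hence $\|\mathcal D-P_\epsilon Q(\rho,\rho)\|_0\le C\epsilon^2(J+m_2)$.

*Step 2: from $P_\epsilon Q(\rho,\rho)$ to $Q(g,g)$.* Let $\mathcal C\Phi=P_\epsilon(|x|^\gamma\Phi)-|x|^\gamma P_\epsilon\Phi$ and $E=\mathcal C(\rho\otimes\rho)$. Then
$$P_\epsilon Q(\rho,\rho)-Q(g,g)=\int\mathcal RE\,dw.$$
The kernel of $\mathcal C$ is $G_\epsilon(X-Y)(|y|^\gamma-|x|^\gamma)$, where $x,y$ are the relative velocities of $X,Y\in\mathbb R^6$. The field $\Omega_j$ annihilates $|x|^\gamma$ and has size at most $C|x|$. So the cases $j=0$ and $j=1$ of (20) give
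$$\|\mathcal C\Phi\|_{L^1}\le C\epsilon^a\int(1+|x|^{\gamma-a})|\Phi|,\qquad\|\Omega_j\mathcal C\Phi\|_{L^1}\le C\int(1+|x|^\gamma)|\Phi|.$$

Since $\gamma-a>-3$, and $\|\rho\|^2_{L^2}\le CZ^{3/2}$ by (1), the first bound gives
$$\|E\|_{L^1}\le C\epsilon^a(Z^{3/2}+m_2).$$
Next, $\Delta_SE=\sum_j\Omega_j\,\mathcal C\,\Omega_j(\rho\otimes\rho)$. The second bound, (1) and Cauchy–Schwarz give
$$\|\Delta_SE\|_{L^1}\le C\iint(|x|^{-2}+|x|^2)\,|\nabla\rho(v)|\,\rho(w)\,dv\,dw\le C\big(Z^{3/2}+\sqrt{Zm_4}\big).$$

The identity $\partial_\theta(\sin\theta\,\partial_\theta A_\theta)=\sin\theta\,A_\theta\Delta_S$ shows that, for $\theta\le\pi/2$,
$$\|(A_\theta-1)E\|_{L^1}\le C\min\big(\|E\|_{L^1},\theta^2\|\Delta_SE\|_{L^1}\big).$$
Integrating against $\beta$, and recalling that $s=\nu/2<1$,
$$\|\mathcal RE\|_{L^1}\le C\|E\|_{L^1}^{1-s}\|\Delta_SE\|_{L^1}^s\le C\epsilon^{a(1-s)}(Z^2+m_4).$$

*Step 3: weights.* For every $k$, (2) gives $\|\mathcal D\|_k\le C_k\epsilon^{-2}(J+m_{2k+3})$, and (5) gives $\|Q(g,g)\|_k\le C_k\epsilon^{-5}m_{2k+7}^2$. The powers of $\epsilon$ do not depend on $k$. Combine these with Steps 1 and 2 through $\|\cdot\|_4\le C\|\cdot\|_0^{1-4/k}\|\cdot\|_k^{4/k}$. For large $k$ this proves the lemma, with $a'=a(1-s)/2$ and $p=2k+8$. ∎

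## 8. Proof of Theorem 1

Take $A$ from Proposition 5 and $a',p$ from Lemma 9. Set $T=N^{\alpha_0}$ and $R=T^{2p+1}$, where $\alpha_0>0$ is so small that
$$\epsilon^{a'}T^{4p+2}\le R^{-A}.\tag{21}$$
The number $\alpha_0$ depends only on the kernel. We may assume that $N$ is large, since for each $N$ all the quantities in the theorem are bounded in time.

**Step 1: the noise.** Let $g_t$ be the function $g$ built from $\mathbf V_t$. Let $\mathcal D^\tau$ be $\mathcal D$ with $L^\tau$ in place of $L$. Then
$$g_t=f_0+\int_0^t\mathcal D^\tau(\mathbf V_r)\,dr+\xi_t,$$
where $\xi$ is a martingale in the Hilbert space $\mathsf H=H^4_{19}$, with $\xi_0=g_0-f_0$. Note that $[\cdot]_{19}\le C\|\cdot\|_{\mathsf H}$.

By independence and the smoothness of $f_0$,
$$\mathbb E\|\xi_0\|^2_{\mathsf H}\le C(\epsilon^4+N^{-1}\epsilon^{-11}).$$
By (2), a collision of $v_i$ and $v_j$ with angle $\theta$ changes $g$ by at most $CN^{-1}\epsilon^{-8}\theta|x|^2(\langle v_i\rangle+\langle v_j\rangle)^{19}$ in $\mathsf H$. By (16) and $0<\gamma+4<5$, the predictable quadratic variation of $\xi$ grows at rate at most $CN^{-1}\epsilon^{-16}m_{43}$.

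Stop the process when $m_p$ first exceeds $T^{2p}$. Doob's inequality gives $\mathbb E\sup_{t\le T}\|\xi_t\|^2_{\mathsf H}\le C\epsilon^4T^{2p+1}$ for the stopped martingale. Combine this with Lemma 8 and (21). With probability at least $1-C/T$, both (19) and $\sup_{t\le T}[\xi_t]_{19}\le\epsilon$ hold.

**Step 2: the error from $\tau$.** Fix $N$. Since $L^\tau=\frac1\tau\int_0^\tau e^{rL}L\,dr$, the quantity $\|(L^\tau-L)\Gamma(v,w)\|_4$ tends to $0$ as $\tau\to0$, uniformly on compact subsets of $\{v\ne w\}$. By (2) and (16), it is at most $C_N|x|^{\gamma+2}(\langle v\rangle+\langle w\rangle)^4$.

We have $\mathbb EJ\le I(f_0)$, and the total energy is conserved and has all moments. So, uniformly in $t$ and $\tau$, the two-particle laws are tight on $\{v\ne w\}$, and the majorant has a bounded moment of order $3/2$. Hence
$$\mathbb E\int_0^T\|\mathcal D^\tau-\mathcal D\|_4\,dt\to0\qquad(\tau\to0).$$
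For small $\tau$, the integral is therefore at most $\epsilon$ with probability at least $1-1/T$.

**Step 3: times $t\le T$.** On the intersection of these events, Lemma 9 shows that $e=\mathcal D^\tau-Q(g,g)$ satisfies $\int_0^T\|e\|_4\,dt\le C\epsilon^{a'}T^{4p+1}$. Also $\|g\|_{30}\le Cm_p$ and $I(g)\le Z$. By (19) and (21), Proposition 5 applies. Thus
$$\mathbb P\Big(\sup_{t\le T}\|g_t-f_t\|_4>R^{-1}\Big)\le C/T.$$

We have $W_2^2(g_t,f_t)\le C\|g_t-f_t\|_4$, and the empirical measure of $\mathbf V_t$ is within $C\epsilon$ of $g_t$ in $W_2$. On the exceptional event, its squared distance to $f_t$ is at most $2m_2(\mathbf V_0)+6$, which is bounded in $L^2(\mathbb P)$. Letting $\tau\to0$ by (17), we obtain
$$\mathbb E\,W_2^2(\mu^N_t,f_t)\le CT^{-1/2}\qquad(t\le T).$$

Take independent configurations with laws $F^N_t$ and $f_t^{\otimes N}$. Match their points optimally, then relabel both by the same uniform random permutation. By symmetry, this is a coupling of the two laws. With (T5), it gives
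$$\tfrac1NW_2^2(F^N_t,f_t^{\otimes N})\le2\,\mathbb EW_2^2(\mu^N_t,f_t)+CN^{-1/2}\le CT^{-1/2}.$$
Both laws have Fisher information at most $NI(f_0)$, and they have the same mean energy. The HWI inequality gives
$$\big|\tfrac1NH(F^N_t|M^{\otimes N})-H(f_t|M)\big|\le CT^{-1/4}\qquad(t\le T).\tag{22}$$

**Step 4: times $t\ge T$.** The Markov semigroup $S_t$ preserves $M^{\otimes N}$, so $H(F^N_t|M^{\otimes N})$ is nonincreasing. By (22) at time $T$ and Lemma 3,
$$\tfrac1NH(F^N_t|M^{\otimes N})+H(f_t|M)\le CT^{-1/4}\qquad(t\ge T).$$
So (22) holds for all $t$. Talagrand's inequality and the triangle inequality then give $\frac1NW_2^2(F^N_t,f_t^{\otimes N})\le CT^{-1/4}$ for all $t$. Moreover, by (T5),
$$\mathbb EW_2^2(\mu^N_t,f_t)\le\tfrac2NW_2^2(F^N_t,f_t^{\otimes N})+CN^{-1/2}.$$
This proves (a) and (c). The last assertion of the theorem follows from (c) and Lemma 3.

**Step 5: marginals.** For probability densities $F,F'$ in any dimension,
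$$\|F-P_\eta F\|_{L^1}\le\eta\sqrt{I(F)},\qquad\|P_\eta(F-F')\|_{L^1}\le W_2(F,F')/\eta.$$
By symmetry, $I(F^{N,k}_t)\le kI(f_0)$ and $W_2^2(F^{N,k}_t,f_t^{\otimes k})\le CkT^{-1/4}$. Taking $\eta=T^{-1/16}$ proves (b). The theorem holds with $\alpha=\alpha_0/16$. ∎

## 9. Proof of Theorem 2

Cortez and Fontbona [CF, §2.2] couple the particles with cutoff nonlinear processes $U^1,\dots,U^N$. Write $\bar f_t$ for their common law. The construction has three properties.

- The initial values are independent.
- Each $U^i$ is a Markov jump process with bounded rate with respect to the joint filtration $(\mathcal F_t)$. Indeed, its driving point measure has a deterministic $(\mathcal F_t)$-compensator.
- At most two of the processes jump at any given time.

Fix $t$ and a Borel set $E$, and let $X^i_r=\mathbb P(U^i_t\in E\mid\mathcal F_r)$ for $r\le t$. By the Markov property, $X^i_r=\psi(r,U^i_r)$, where $\psi$ is Lipschitz in $r$. So $X^i$ is a bounded martingale of finite variation, and it jumps only when $U^i$ does. The third property gives
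$$\Big(\sum_i\Delta X^i_r\Big)^2\le2\sum_i(\Delta X^i_r)^2.$$
Summing over the jumps, and using independence at time $0$,
$$\operatorname{Var}\Big(\sum_i\mathbf 1_E(U^i_t)\Big)\le2\sum_i\operatorname{Var}\mathbf 1_E(U^i_t)\le2N\bar f_t(E).$$
The same argument applies to any $N-1$ of the processes.

This is the input needed in (T5). So the empirical measures of these families satisfy $\mathbb EW_2^2(\cdot,\bar f_t)\le CN^{-1/2}$, uniformly in time and in the cutoff.

The proof of [CF, Theorem 1] bounds $\mathbb EW_2^2(\mu^N_t,f_t)$ by three terms: the initial error, $C(1+t)^2$ times the supremum of the quantity just estimated, and a term that vanishes with the cutoff. This gives the first assertion.

The proof of [CF, Theorem 2] first reduces to the Boltzmann sphere, at the cost of the initial error plus $CN^{-1/2}$. It then combines the first assertion with the long-time bound $C(1+t)^{-d}+CN^{-1/2}$, valid for every $0<d<p-2$. Switching between the two bounds at $1+t=N^{1/(2d+4)}$ gives the rate $N^{-d/(2d+4)}$. Letting $d\uparrow p-2$ proves the second assertion. ∎
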